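\documentclass{amsart}

\usepackage{amsfonts,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\ep}{\epsilon}
\newcommand{\cz}{\mu_{\rm CZ}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Invariant sets near elliptic fixed points and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\setcounter{tocdepth}{1}

\begin{abstract}
We prove that a non-resonant elliptic fixed point of a symplectic map is never an isolated invariant set. Moreover, if it is not accumulated by periodic orbits then it lies in arbitrarily small nontrivial invariant continua. This extends to all dimensions, for symplectic maps, a theorem of Le Calvez and Yoccoz. No Diophantine, twist or global hypothesis is needed. As an application, a non-resonant closed Reeb orbit is locally maximal if, and only if, it is hyperbolic.
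\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The linearization of a map at a hyperbolic fixed point determines the nearby dynamics: every other orbit leaves a small neighborhood, in the future or in the past. At an elliptic fixed point the linearized map has many bounded orbits, and it is an old problem to decide how much of this survives in the nonlinear system. The Birkhoff--Lewis theorem~\cite{BL} and KAM theory produce periodic orbits and invariant tori under conditions on the higher order terms. Without such conditions these objects may be absent; see~\cite{FS} for smooth elliptic points not accumulated by Lagrangian invariant tori.

In the plane something always survives. Le Calvez and Yoccoz~\cite{LCY} proved that an irrationally elliptic fixed point of an area-preserving map is accumulated by other complete orbits; see also Franks~\cite{Fr}. For holomorphic germs P\'erez-Marco~\cite{PM} found invariant continua through the fixed point, the so-called hedgehogs. These proofs are two-dimensional. In higher dimensions Floer theory has given analogous statements under global hypotheses. Ginzburg and G\"urel~\cite{GG3} showed that no fixed point of a Hamiltonian pseudo-rotation of $\C P^n$ is an isolated invariant set, and \c{C}ineli, Ginzburg, G\"urel and Mazzucchelli~\cite{CGGM} obtained the corresponding result for nondegenerate dynamically convex Reeb pseudo-rotations of the sphere. See~\cite{AS,CGP} for other global results on invariant sets. To our knowledge, it has remained open whether the local theorem holds in any dimension greater than two. The purpose of this work is to prove that it does.

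\subsection{Main result}

Let $\varphi$ be a germ of symplectic diffeomorphism of $\R^{2n}=\C^n$ fixing the origin. For a compact set $B$ in its domain, $\Inv(B)$ denotes the union of the complete orbits $(z_i)_{i\in\Z}$, $z_{i+1}=\varphi(z_i)$, contained in $B$. This is a compact invariant set. The fixed point is called \emph{locally maximal}, or an isolated invariant set, if $\Inv(B)=\{0\}$ for some compact neighborhood $B$ of $0$.

\begin{definition}\label{def_nonres}
A linear symplectic map of $\C^n$ is a \emph{non-resonant rotation} if it is symplectically conjugate to ${\rm diag}(e^{2\pi i\theta_1},\dots,e^{2\pi i\theta_n})$, where
\begin{equation}\label{nonres}
l_1\theta_1+\dots+l_n\theta_n\notin\Z \quad\text{for all integers } l_1,\dots,l_n\geq0, \text{ not all zero.}
\end{equation}
\end{definition}

Only relations with non-negative coefficients are excluded. In particular, the definition covers every linear symplectic map with eigenvalues $e^{\pm2\pi i\theta_j}$ such that $1,\theta_1,\dots,\theta_n$ are rationally independent. For $n=1$ it says that $\theta_1$ is irrational.

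Recall that the displacement energy of a compact set $C\subset\R^{2n}$ is the infimum of the Hofer norms $\int_0^1(\max G_t-\min G_t)\,dt$ of the compactly supported Hamiltonians $G$ whose time-one map sends $C$ off itself. It vanishes if $C$ is a point.

\begin{theorem}\label{main}
Let $\varphi$ be a germ of $C^2$ symplectic diffeomorphism of $(\R^{2n},0)$, $n\geq1$, such that $d\varphi(0)$ is a non-resonant rotation. Let $B$ be a sufficiently small closed ball centered at $0$, and let $C$ be the connected component of $0$ in $\Inv(B)$. Then at least one of the following holds:
\begin{itemize}
\item[i)] $B$ contains a periodic orbit other than $0$;
\item[ii)] $C$ meets $\partial B$;
\item[iii)] $C$ has positive displacement energy.
\end{itemize}
In particular, $0$ is not locally maximal.
\end{theorem}

In cases ii) and iii) the set $C$ is a nontrivial invariant continuum, {\it i.e.}, a compact connected invariant set with more than one point. In case iii) its upper box dimension is at least $n$, since otherwise $C-C$ would have measure zero and arbitrarily small translations would displace $C$. We do not know whether alternative iii) can be omitted.

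Condition~\eqref{nonres} cannot be replaced by irrationality of the $\theta_j$. In \S\ref{example} we exhibit a locally maximal fixed point in $\R^4$ with rotation numbers $(\theta,-\theta)$, for any $\theta$. When $\theta$ is irrational all its iterates have fixed point index one, so the index argument of~\cite{LCY} has no direct counterpart in higher dimensions. We do not decide which of the other resonant rotations can occur at a locally maximal point.

Part of our argument resembles the approach of Hryniewicz and Macarini~\cite{HM} to an isolated periodic orbit. They confine holomorphic curves to an isolating neighborhood, reduce the resulting local homology to that of the return map, and control it uniformly under iteration with the help of~\cite{GG1}. We also confine curves, near an isolated invariant set. Here the local Floer homology of every iterate has rank one, and the information lies in the products between different iterates.

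Theorem~\ref{main} rests on two facts. The first is that confinement holds up to an energy $\ep>0$ which does not depend on the iteration (Proposition~\ref{crossing}). This is a version of the crossing energy theorem of Ginzburg and G\"urel~\cite{GG2,GG3}. The second is that, along suitable iterations, the generator given by the fixed point behaves as an idempotent for the pair-of-pants product (Proposition~\ref{local_product}). Such local products were computed in~\cite{CGG}. The new step is to insert in the iterated map a small bump which vanishes near $C$. Taking powers, the bump becomes as tall as we please, while $\ep$ does not change. If $C$ had zero displacement energy, a tall bump would produce a Floer cylinder ending at the fixed point with energy less than $\ep$. This last mechanism is the one by which Hingston~\cite{Hi} and Ginzburg~\cite{Gi} dispose of symplectically degenerate maxima, and the combination of products with displacement is familiar from Entov and Polterovich~\cite{EP}.

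\subsection{Applications}

The center space of a fixed point of a symplectic map is the sum of the generalized eigenspaces of the linearization for eigenvalues on the unit circle. It is a symplectic subspace, and it is trivial precisely when the point is hyperbolic. We call the fixed point \emph{non-resonant} if it is hyperbolic or the linearization restricts to a non-resonant rotation of the center space. The same terminology applies to periodic points and closed characteristics, by means of their first return maps.

\begin{theorem}\label{dichotomy}
A non-resonant fixed point of a smooth symplectic map is locally maximal if, and only if, it is hyperbolic. If it is not hyperbolic then each of its neighborhoods contains either another periodic orbit or a nontrivial invariant continuum through the fixed point.
\end{theorem}

In the next statement the hypersurface need not be compact or of contact type. Thus it applies to Reeb flows, to geodesic flows and to regular energy levels of autonomous Hamiltonian systems.

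\begin{corollary}\label{cor_flows}
Let $\gamma$ be a non-resonant closed characteristic of a smooth hypersurface in a symplectic manifold. Then $\gamma$ is locally maximal if, and only if, it is hyperbolic. If it is not hyperbolic then each of its neighborhoods contains either a geometrically distinct closed characteristic or an invariant continuum properly containing $\gamma$.
\end{corollary}

The local theorem of~\cite{LCY} was designed to prove that no homeomorphism of a finitely punctured sphere is minimal. We obtain the following statement of the same kind.

\begin{corollary}\label{cor_minimal}
Let $\varphi$ be a smooth symplectic diffeomorphism of a symplectic manifold, with a non-resonant periodic point which is not hyperbolic. Then $\varphi$ has infinitely many compact invariant sets, and it is not minimal on the complement of any finite invariant set.
\end{corollary}

Finally, in half of the dimensions one can dispense with the dynamical convexity assumed in~\cite{CGGM}, at the price of excluding resonances.

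\begin{corollary}\label{cor_starshaped}
Suppose that all prime closed characteristics of a smooth compact star-shaped hypersurface in $\R^{4k}$ are non-resonant. Then its characteristic flow has infinitely many compact connected invariant sets.
\end{corollary}

\vskip .2cm

\noindent {\bf Organization of the paper.} Section~\ref{preliminaries} collects the facts on rotation numbers and Floer complexes that we use. In Section~\ref{isolating} we study Floer cylinders near an isolated invariant set, and in Section~\ref{products} we compute the local products. Theorem~\ref{main} is proved in Section~\ref{proof_main}. Section~\ref{proof_appls} contains the proofs of the applications and the resonant example.

\vskip .2cm

\noindent {\bf Note.} All of the Floer theory below takes place on a torus, with $\Z_2$-coefficients. No bubbling occurs, and only classical transversality results are needed.

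\section{Preliminaries}\label{preliminaries}

\subsection{Rotation numbers}

We write $\{x\}=x-\lfloor x\rfloor$. Condition~\eqref{nonres} enters the argument only through the next lemma.

\begin{lemma}\label{small_angles}
If $\theta=(\theta_1,\dots,\theta_n)$ satisfies~\eqref{nonres} then for every $\delta>0$ there is an integer $k\geq1$ such that $0<\{k\theta_j\}<\delta$ for all $j$.
\end{lemma}

\begin{proof}
The positive multiples of $\theta$ are dense in a closed subgroup $G\subset\R^n/\Z^n$. Its Lie algebra $\mathfrak g$ is the orthogonal complement of the group $\Lambda=\{l\in\Z^n: l\cdot\theta\in\Z\}$. It suffices to show that $\mathfrak g$ meets the open positive orthant. If it does not, the separation theorem gives a nonzero vector with non-negative entries in the real span of $\Lambda$. Such vectors, together with $0$, form a rational polyhedral cone, so one of them is rational. A positive multiple of it lies in $\Lambda$, contradicting~\eqref{nonres}.
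\end{proof}

\subsection{Floer complexes}\label{floer}

Let $M=\R^{2n}/(L\Z)^{2n}$, where $L\geq10$, with the standard symplectic form $\omega$, complex structure $J=i$ and flat metric. We identify the ball of radius $L/2$ about $0$ with its image in $M$. Our sign convention is $i_{X_K}\omega=-dK$, that is, $X_K=J\nabla K$.

Let $K:\R/\ell\Z\times M\to\R$ be a smooth Hamiltonian. By an \emph{orbit} of $K$ we mean a contractible $\ell$-periodic trajectory $x$ of $X_K$. Its action is
\[
\A(x)=\int_0^\ell K_t(x(t))\,dt-\int_{\bar x}\omega,
\]
where $\bar x$ is any capping disk. A Floer cylinder is a finite-energy solution $u:\R\times\R/\ell\Z\to M$ of
\begin{equation}\label{floer_eq}
\partial_su+J(\partial_tu-X_K(t,u))=0.
\end{equation}
If it runs from $x$ to $y$ then its energy is $E(u)=\iint|\partial_su|^2=\A(x)-\A(y)$.

We call $K$ regular if its orbits are nondegenerate and its Floer cylinders are transversely cut out. In this case the Floer complex $(CF_*(K),\partial)$ over $\Z_2$ is defined. It is graded by the Conley--Zehnder index, normalized so that a nondegenerate maximum of a small autonomous Hamiltonian has index $n$. For a chain $x$ we denote by $\A(x)$ the largest action of an orbit occurring in $x$, with $\A(0)=-\infty$, and by $\langle x,y\rangle\in\Z_2$ the coefficient of the orbit $y$ in $x$.

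One has $HF_n(K)\simeq H_{2n}(M;\Z_2)=\Z_2$. Let $c(K)$ be the least action of a cycle representing the nonzero class. We use the following results, stated for $\ell=1$.

\begin{itemize}
\item[(a)] \cite{Sch,U1} The function $c$ extends continuously to all Hamiltonians and is invariant under reparametrization of time. If $K\leq K'+r(t)$ then $c(K)\leq c(K')+\int_0^1r(t)\,dt$.
\item[(b)] \cite{FGS,U1} If $K$ is supported in an open set which is displaced by a Hamiltonian of Hofer norm at most $e$, then $c(K)\leq e$.
\item[(c)] \cite{U2} If $K$ is regular and $x\in CF_*(K)$ is a boundary, then $x=\partial y$ for a chain $y$ with $\A(y)\leq\A(x)+\int_0^1(\max K_t-\min K_t)\,dt$.
\end{itemize}

\subsection{Hamiltonian connections}\label{connections}

Let $\Sigma$ be a sphere with $r\in\{1,2\}$ input punctures and one output puncture, equipped with cylindrical ends. A connection on $\Sigma$ is a $1$-form $\K$ with values in $C^\infty(M)$ which equals $K^i_t\,dt$ on the $i$-th input end and $K^0_t\,dt$ on the output end. We consider maps $u:\Sigma\to M$ satisfying $(du-X_\K)^{0,1}=0$ and asymptotic to orbits $x_1,\dots,x_r$ at the inputs and $x_0$ at the output. Their energy is
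\begin{equation}\label{energy}
E(u)=\frac12\int_\Sigma|du-X_\K|^2=\sum_{i=1}^r\A(x_i)-\A(x_0)+\int_\Sigma R(u),
\end{equation}
where $R$ is the curvature of $\K$. Its sign is chosen so that $R=\partial_sK\,ds\wedge dt$ for a homotopy $\K=K_{s,t}\,dt$ on the cylinder. The linearized operator at $u$ has index
\begin{equation}\label{index}
\sum_{i=1}^r\cz(x_i)-\cz(x_0)-(r-1)n.
\end{equation}
For regular data, counting the solutions of index zero gives a chain map $\Phi$. If $r=1$ it is a continuation map, and induces an isomorphism in homology. If $r=2$ it is the pair-of-pants product, which we write as $x\cdot x'$; see~\cite{Sch}.

\section{Isolating neighborhoods}\label{isolating}

\subsection{A global model}\label{model}

Let $\varphi$ be as in Theorem~\ref{main}. Condition~\eqref{nonres} is invariant under $\theta\mapsto-\theta$, so after a linear change of coordinates we may assume that $d\varphi(0)={\rm diag}(e^{-2\pi i\theta_j})$.

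\begin{lemma}\label{extension}
There is a Hamiltonian $H:\R/\Z\times\R^{2n}\to\R$, continuous together with its first two space derivatives, such that:
\begin{itemize}
\item $H_t=0$ for $t$ outside a compact subset of $(0,1/2)$, and $X_H$ is supported in the unit ball;
\item $H_t(z)=-\pi h(t)\sum_j\theta_j|z_j|^2+o(|z|^2)$, where $h$ is smooth and $\int_0^1h=1$;
\item the time-one map of $H$ agrees with $\varphi$ near $0$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\varphi=d\varphi(0)\circ\varphi_1$. Near $0$ the map $\varphi_1:(q,p)\mapsto(Q,P)$ is given by $Q=q+\partial_PW(q,P)$, $p=P+\partial_qW(q,P)$, for a $C^3$ function $W$ with vanishing $2$-jet at $0$. After cutting off at a small radius, $W$ is compactly supported and $C^2$-small. Then the functions $sW$, $s\in[0,1]$, generate a compactly supported symplectic isotopy, of class $C^2$ in all variables, which fixes $0$ with identity linearization. Its Hamiltonian is $C^2$ in the space variables and, after adding a function of time, has vanishing $2$-jet at $0$. Concatenate it with a cut-off of $-\pi\sum_j\theta_j|z_j|^2$ and reparametrize time.
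\end{proof}

We regard $H$ as a Hamiltonian on $M$, and from now on $\varphi$ denotes its time-one map. In Theorem~\ref{main}, ``sufficiently small'' means that $B$ lies in the unit ball and in the region where this map agrees with the given germ. We set $S=\Inv(B)$.

\subsection{Chains}

A $\delta$-chain is a sequence $(z_i)_{i\in\Z}$ satisfying ${\rm dist}(z_{i+1},\varphi(z_i))\leq\delta$ for all $i$.

\begin{lemma}\label{chains}
If $F\subset B$ is compact and disjoint from $S$, then there is $\delta>0$ such that no $\delta$-chain contained in $B$ meets $F$.
\end{lemma}

\begin{proof}
Otherwise there are $1/\nu$-chains $(z^\nu_i)$ in $B$ with $z_0^\nu\in F$. A diagonal subsequence converges to a complete orbit in $B$ through a point of $F$.
\end{proof}

\subsection{Cylinders of low energy}

Fix a compact neighborhood $N\subset B$ of $0$ such that $\partial N\cap S=\emptyset$. A loop $x:\R/\ell\Z\to M$, $\ell\in\Z_{>0}$, will be called \emph{confined} if $x(i)\in N$ for every integer $i$.

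\begin{proposition}\label{crossing}
There are $\delta_0,\ep>0$, depending only on $H$ and $N$, with the following property. Let $\ell\geq1$ be any integer and let $K$ be a smooth $\ell$-periodic Hamiltonian on $M$ satisfying
\begin{equation}\label{close}
\sup|\nabla K-\nabla H|<\delta_0,\qquad \sup|\nabla^2K-\nabla^2H|<1.
\end{equation}
Assume that the constant loop at $0$ is an orbit of $K$, and that it is the only confined one. Then every Floer cylinder which joins this orbit to a different orbit, in either direction, has energy at least $\ep$.
\end{proposition}

\begin{proof}
Put $C_0=\sup|\nabla^2H|+1$. Let $\delta$ be given by Lemma~\ref{chains} for $F=\partial N$, and set $\delta_0=\delta e^{-C_0}/2$.

Let $u$ be a Floer cylinder. Differentiating~\eqref{floer_eq} we see that $\xi=\partial_su$ satisfies
\[
\partial_s\xi+J\partial_t\xi+\nabla^2K_t(u)\,\xi=0 .
\]
Hence $|\partial_s\xi+J\partial_t\xi|\leq C_0|\xi|$. Apply the interior estimates for the Cauchy--Riemann operator on disks of radius at most $1/4$, first in $L^2$ and then in $L^4$, together with the embeddings $W^{1,2}\subset L^4$ and $W^{1,4}\subset C^0$. This gives $\sup|\xi|\leq C_1\sqrt{E(u)}$, where $C_1$ depends only on $C_0$ and $n$. We set $\ep=(\delta_0/C_1)^2$.

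Suppose that $E(u)<\ep$ and that one end of $u$ is at $0$. By~\eqref{floer_eq} and~\eqref{close}, we have $|\partial_tu-X_H(t,u)|\leq2\delta_0$. Gronwall's inequality shows that $(u(s,i))_{i\in\Z}$ is a $\delta$-chain for every $s$. If the loop $u(s,\cdot)$ is confined then this chain lies in $B$, so it misses $\partial N$. Therefore the set of $s$ for which $u(s,\cdot)$ is confined is open. It is also closed and nonempty, and so it is all of $\R$. Thus the other end of $u$ is a confined orbit, which must be $0$.
\end{proof}

It is essential that $\ep$ does not depend on the period $\ell$. Note that it does not depend on the size $L$ of the torus either.

\section{Local products}\label{products}

We denote by $o$ the constant loop at the origin.

\begin{definition}\label{admissible}
A smooth connection $\K$ as in \S\ref{connections} is \emph{admissible} if:
\begin{itemize}
\item[A1)] its curvature satisfies $R\leq0$;
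\item[A2)] $\K(z)=-\pi\sum_j|z_j|^2\alpha_j+O(|z|^3)$ near $z=0$, where the $\alpha_j$ are closed $1$-forms on $\Sigma$;
\item[A3)] for each $j$, the periods of $\alpha_j$ over the input ends are not integers, and their fractional parts add up to less than $1$.
\end{itemize}
\end{definition}

By A2), $o$ is an orbit of action zero at every end. If $\vartheta_1,\dots,\vartheta_n$ are the periods of the $\alpha_j$ over an end, then the linearized return map at $o$ is ${\rm diag}(e^{-2\pi i\vartheta_j})$ and
\[
\cz(o)=\sum_j(2\lfloor\vartheta_j\rfloor+1).
\]
The output period of $\alpha_j$ is the sum of its input periods. Hence A3) implies that $o$ is nondegenerate at all ends, and that the index~\eqref{index} of the constant solution $u\equiv0$ vanishes.

\begin{proposition}\label{local_product}
Given finitely many admissible connections, there is $\hbar>0$ with the following property. For every $\sigma>0$, the connections and the Hamiltonians at their ends can be made regular by arbitrarily $C^\infty$-small perturbations, vanishing near $z=0$, so that each resulting operation $\Phi$ satisfies
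\begin{equation}\label{filtered}
\A(\Phi(x_1,\dots,x_r))\leq\A(x_1)+\dots+\A(x_r)+\sigma
\end{equation}
for all chains $x_1,\dots,x_r$, and
\begin{equation}\label{multiplicative}
\langle\Phi(x_1,\dots,x_r),o\rangle=\prod_{i=1}^r\langle x_i,o\rangle\qquad\text{whenever }\ \sum_{i=1}^r\A(x_i)\leq\hbar .
\end{equation}
Ends carrying the same Hamiltonian receive the same perturbation.
\end{proposition}

\begin{proof}
Since $o$ is nondegenerate, we can choose a closed ball $D$ about $0$ such that $o$ is the only orbit contained in $D$, for each of the Hamiltonians at the ends. All perturbations will be supported in $M\setminus D$.

A solution with image in $D$ solves the unperturbed equation and has all of its ends at $o$. By~\eqref{energy} and A1) its energy is zero, so that it is horizontal: $du=X_\K$. A horizontal map is determined by its value at one point, and on an end it is independent of $s$. Thus this solution is $u\equiv0$. Likewise, a Floer cylinder in $D$ is constant.

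The constant solution is regular. Indeed, its linearized operator is
\[
(\xi_j)\mapsto\big((d\xi_j+2\pi i\alpha_j\xi_j)^{0,1}\big).
\]
An element of the kernel decays exponentially at the ends. As $\alpha_j$ is closed, the energy identity for this linear equation gives $d\xi_j+2\pi i\alpha_j\xi_j=0$. So $|\xi_j|$ is constant, hence zero. The operator is injective and has index zero, and is therefore onto.

All other orbits and solutions leave $D$. Consequently, generic perturbations supported in $M\setminus D$ achieve nondegeneracy and transversality, by the usual argument; see~\cite{FHS} for the case of cylinders. The curvature is compactly supported in $\Sigma$, so for small perturbations the last term in~\eqref{energy} is at most $\sigma$. This proves~\eqref{filtered}.

We claim that there is $\hbar>0$ such that, for all sufficiently small perturbations, the only solution with output $o$ and energy at most $2\hbar$ is $u\equiv0$. If not, there are solutions $u_\nu\not\equiv0$ with output $o$, for perturbations tending to zero, such that $E(u_\nu)\to0$. There is no bubbling, so a subsequence converges in $C^\infty_{\rm loc}$ to a horizontal map $u_\infty$. Similarly, any sequence of translates of the $u_\nu$ along an end subconverges to an $s$-independent solution, that is, to an orbit of the unperturbed Hamiltonian.

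Follow the output end inwards, starting from infinity. If for infinitely many $\nu$ there were a first circle whose image under $u_\nu$ touches $\partial D$, then in the limit we would get an orbit contained in $D$ and touching $\partial D$, which is impossible. So $u_\nu$ maps the output end into $D$ for large $\nu$. Then $u_\infty$ equals $o$ on this end, and $u_\infty\equiv0$. Hence $u_\nu\to0$ on the compact part of $\Sigma$. The same first-circle argument, now going outwards along the input ends, shows that $u_\nu(\Sigma)\subset D$ for large $\nu$. Thus $u_\nu\equiv0$, a contradiction which proves the claim.

We may assume that $\sigma\leq\hbar$. If $\sum_i\A(x_i)\leq\hbar$ then, by~\eqref{energy}, every solution contributing to $\langle\Phi(x_1,\dots,x_r),o\rangle$ has energy at most $2\hbar$. It is therefore the constant one, and~\eqref{multiplicative} follows.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proof_main}

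Arguing by contradiction, suppose that i), ii) and iii) all fail. Thus $0$ is the only periodic orbit in $B$, the component $C$ lies in the interior of $B$, and $C$ has zero displacement energy.

\subsection{Choice of the constants}\label{constants}

The order of the following choices matters.

\medskip

\noindent{\it The neighborhood $N$ and the energy $\ep$.} A component of a compact metric space is the intersection of the open and closed subsets which contain it. Hence every neighborhood of $C$ in $\R^{2n}$ contains an open and closed subset of $S$ containing $C$. Take such a subset $S_0$ in the interior of $B$, and a compact neighborhood $N\subset B$ of $S_0$ disjoint from $S\setminus S_0$. Then $\partial N\cap S=\emptyset$. Let $\delta_0,\ep$ be given by Proposition~\ref{crossing}.

\medskip

\noindent{\it The function $f$.} Some open neighborhood $V$ of $C$ is displaced by a compactly supported Hamiltonian of Hofer norm at most $\ep/4$. We fix $L$ so large that this displacement takes place in $M$. Take an open and closed subset $S_1$ of $S$ with $C\subset S_1\subset V$. Choose a smooth function $f:M\to[0,1]$ which equals $0$ near $S_1$ and equals $1$ near $(S\setminus S_1)\cup(M\setminus V)$. Then
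\begin{equation}\label{f}
f=0\ \text{ near }0,\qquad \supp(df)\cap S=\emptyset,\qquad \supp(1-f)\subset V.
\end{equation}

\medskip

\noindent{\it The number $m$ of factors.} Fix a smooth function $\beta\geq0$ supported in $(1/2,1)$ with $\int\beta=1$. Recall that $H$ vanishes during this part of each period. Given $k\geq1$ and $\eta>0$, define the $k$-periodic Hamiltonian
\[
K_1=H_t+\eta\,\beta(t-k+1)f,\qquad t\in[0,k].
\]
Its time-$k$ map is $\psi\circ\varphi^k$, where $\psi$ is the time-one map of $\eta f$.

\begin{lemma}\label{only_o}
If $\eta$ is small enough then, for every $k\geq1$, the Hamiltonian $K_1$ satisfies~\eqref{close} and $o$ is its only confined orbit.
\end{lemma}

\begin{proof}
The first assertion is clear. Let $x$ be a confined orbit. Then $(x(i))_{i\in\Z}$ is a $\delta$-chain in $B$ with $\delta=\eta\sup|\nabla f|$. By~\eqref{f} and Lemma~\ref{chains}, it misses $\supp(df)$ if $\eta$ is small, and how small does not depend on $k$. Now $\psi$ preserves $\supp(df)$ and is the identity outside this set. So the chain is a periodic orbit of $\varphi$ in $B$, and must be $0$.
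\end{proof}

We fix an integer $m\geq2$ so large that Lemma~\ref{only_o} applies to
\begin{equation}\label{eta}
\eta=\frac{\ep}{2m}.
\end{equation}

\medskip

\noindent{\it The iteration $k$.} Only now do we use Lemma~\ref{small_angles}, to fix $k\geq1$ such that
\begin{equation}\label{k}
0<\{k\theta_j\}<\frac1{m+1}\qquad\text{for all }j.
\end{equation}

\medskip

\noindent{\it The function $g$.} Let $g\leq0$ be a Morse function on $M$ whose only local maximum is $0$, and which equals $-\pi|z|^2$ near $0$. For $\kappa>0$ define the $mk$-periodic Hamiltonian
\[
K_{\rm out}=H_t+\kappa\,\beta(t-mk+1)g,\qquad t\in[0,mk].
\]
The origin is a nondegenerate fixed point of $\varphi^{mk}$, and gives the only confined $mk$-periodic orbit of $H$. This property is stable under $C^1$-small perturbations of the vector field which keep $o$ as an orbit. Indeed, confined orbits of the perturbed fields converge to $o$ by compactness, and near $o$ there is only one orbit by nondegeneracy. We take $\kappa<1/(m+1)$ so small that:
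\begin{itemize}
\item $K_{\rm out}$ satisfies~\eqref{close} and $o$ is its only confined orbit;
\item $\kappa(\max g-\min g)\leq\ep/8$;
\item the $1$-periodic orbits of $\kappa g$ are its critical points, they are nondegenerate, and their Conley--Zehnder indices are the Morse indices minus $n$.
\end{itemize}

\medskip

\noindent{\it Smoothing.} The same stability holds for $K_1$, since $o$ is nondegenerate for $K_1$ as well. So, if $H$ is not smooth, we may replace it in $K_1$, in $K_{\rm out}$ and in all that follows by a $C^2$-close smooth Hamiltonian with the same $2$-jet at $0$, again supported in $t\in(0,1/2)$. Both $K_1$ and $K_{\rm out}$ continue to satisfy the hypotheses of Proposition~\ref{crossing}, and so do their sufficiently small perturbations vanishing near $z=0$.

\subsection{Words and flat connections}

Let $\Gamma$ be the wedge of three circles $a=[0,1/2]/\partial$, $b=[1/2,1]/\partial$ and $c=[1/2,1]/\partial$. Equip them with the $1$-forms
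\[
H_t\,dt,\qquad \eta\beta(t)f\,dt,\qquad \kappa\beta(t)g\,dt,
\]
respectively. These have values in $C^\infty(M)$ and vanish near the vertex. A loop in $\Gamma$ pulls them back to a periodic Hamiltonian. For instance, $K_1$ comes from a loop representing the word $a^kb$, and $K_{\rm out}$ from a loop representing $a^{mk}c$. We choose loops, and hence Hamiltonians, as in the table below. Its last row lists the periods $\vartheta_j$ which determine the linearized flow along $o$; recall that $f$ vanishes near $0$.
\[
\begin{array}{c|c|c|c|c}
\text{Hamiltonian} & K_i,\ 1\leq i\leq m & G & G' & K_{\rm out}\\ \hline
\text{word} & a^{ik}b^i & c & b^{-m}c & a^{mk}c\\ \hline
\vartheta_j & ik\theta_j & \kappa & \kappa & mk\theta_j+\kappa
\end{array}
\]
Explicitly, we take the $1$-periodic Hamiltonians
\[
G_t=\kappa\beta(t)g,\qquad G'_t=-\tfrac{\ep}{2}\,\beta(t+\tfrac12)f+\kappa\beta(t)g,\qquad t\in[0,1],
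\]
where we used $m\eta=\ep/2$.

A map from a pair of pants to $\Gamma$ pulls back the $1$-forms above to a connection, once it is made smooth away from the preimage of a small neighborhood of the vertex. This connection is flat, since it is locally pulled back from an interval, and it satisfies A2). Three loops in $\Gamma$ extend to such a map as soon as the output word is a product of conjugates of the two input words. The identities
\[
a^{(i+1)k}b^{i+1}\ \sim\ (a^{ik}b^i)(ba^k),\qquad ba^k\sim a^kb,\qquad a^{mk}c=(a^{mk}b^m)(b^{-m}c),
\]
where $\sim$ denotes conjugacy, give flat connections for products
\begin{align}
CF(K_i)\otimes CF(K_1)&\to CF(K_{i+1}),\qquad 1\leq i<m,\label{prod1}\\
CF(K_m)\otimes CF(G')&\to CF(K_{\rm out}).\label{prod2}
\end{align}
They satisfy A3), because $m\{k\theta_j\}+\kappa<1$ by~\eqref{k}. We also consider the homotopy
\[
G_t-\chi(s)\tfrac{\ep}{2}\,\beta(t+\tfrac12)f
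\]
from $G$ to $G'$, where $\chi$ increases from $0$ to $1$. It is nonincreasing in $s$, and independent of $s$ near $z=0$. So it is admissible too, and defines a continuation map
\begin{equation}\label{cont}
\Psi:CF(G)\to CF(G').
\end{equation}

Let $\hbar$ be given by Proposition~\ref{local_product} for these finitely many connections, and fix $\sigma>0$ with
\begin{equation}\label{sigma}
(m+3)\sigma<\min\{\hbar,\ep/4\}.
\end{equation}
We perturb the data as in that proposition, without changing notation. We take the perturbations so small that Proposition~\ref{crossing} applies to $K_1$ and $K_{\rm out}$, that $o$ remains the only orbit of $G$ of index $n$, and that $G'$ changes by at most $\sigma$ in the supremum norm.

\subsection{Powers of the fixed point}

\begin{lemma}\label{powers}
There is a chain $x\in CF(K_m)$ such that
\[
\A(x)\leq(m-1)\sigma,\qquad \A(\partial x)\leq-\ep+(m-1)\sigma,\qquad\langle x,o\rangle=1.
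\]
\end{lemma}

\begin{proof}
Using~\eqref{prod1}, define $x_1=o\in CF(K_1)$ and $x_{i+1}=x_i\cdot x_1\in CF(K_{i+1})$. We show by induction that $x_i$ has the three stated properties with $i$ in place of $m$. For $i=1$ the only thing to check is $\A(\partial o)\leq-\ep$, and this is Proposition~\ref{crossing}. In the inductive step, the two inequalities follow from~\eqref{filtered} and
\[
\partial x_{i+1}=\partial x_i\cdot x_1+x_i\cdot\partial x_1.
\]
Since $\A(x_i)+\A(x_1)\leq\hbar$, formula~\eqref{multiplicative} gives $\langle x_{i+1},o\rangle=1$. Take $x=x_m$.
\end{proof}

\subsection{Displacement}

\begin{lemma}\label{killing}
There is a chain $y\in CF(G')$ such that
\[
\A(y)\leq\tfrac58\ep+3\sigma,\qquad\A(\partial y)\leq\sigma,\qquad\langle\partial y,o\rangle=1.
\]
\end{lemma}

\begin{proof}
The orbit $o$ is the only generator of $CF_n(G)$, and $HF_n(G)\neq0$. So $o$ is a cycle representing the nonzero class. Therefore $y_0=\Psi(o)$ represents the nonzero class of $HF_n(G')$. By Proposition~\ref{local_product}, $\A(y_0)\leq\sigma$ and $\langle y_0,o\rangle=1$.

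On the other hand, $g\leq0$ and $\frac\ep2(1-f)$ is supported in $V$. Hence (a) and (b) of \S\ref{floer} give
\[
c(G')\leq c\big(-\tfrac\ep2f\big)+\sigma=-\tfrac\ep2+c\big(\tfrac\ep2(1-f)\big)+\sigma\leq-\tfrac\ep4+\sigma<0 .
\]
So the same class is represented by a cycle $y_1$ with $\A(y_1)<0$. In particular $\langle y_1,o\rangle=0$. The chain $y_0+y_1$ is then a boundary which contains $o$ and has action at most $\sigma$. Finally,
\[
\int_0^1(\max G'_t-\min G'_t)\,dt\leq\tfrac\ep2+\tfrac\ep8+2\sigma,
\]
and (c) of \S\ref{floer} provides the required primitive $y$ of $y_0+y_1$.
\end{proof}

\subsection{Conclusion of the proof}

Multiply the chains of Lemmas~\ref{powers} and~\ref{killing} by means of~\eqref{prod2}. In $CF(K_{\rm out})$ we have
\begin{equation}\label{leibniz}
\partial(x\cdot y)=\partial x\cdot y+x\cdot\partial y.
\end{equation}
We compute the coefficient of $o$ in each term, using~\eqref{sigma} throughout.

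First, $\A(x)+\A(\partial y)\leq m\sigma\leq\hbar$. So~\eqref{multiplicative} gives
\[
\langle x\cdot\partial y,o\rangle=\langle x,o\rangle\langle\partial y,o\rangle=1.
\]
Secondly, by~\eqref{filtered},
\[
\A(\partial x\cdot y)\leq-\tfrac38\ep+(m+3)\sigma<0=\A(o),
\]
and so $\langle\partial x\cdot y,o\rangle=0$. It follows from~\eqref{leibniz} that $\langle\partial(x\cdot y),o\rangle=1$. Thus some orbit occurring in $x\cdot y$ is joined to $o$ by a nonconstant Floer cylinder of $K_{\rm out}$. Its energy is at most
\[
\A(x\cdot y)\leq\tfrac58\ep+(m+3)\sigma<\ep.
\]
This contradicts Proposition~\ref{crossing}, so one of i), ii), iii) holds.

Each of the three alternatives implies $\Inv(B)\neq\{0\}$. Since $B$ can be taken arbitrarily small, $0$ is not locally maximal. Theorem~\ref{main} is proved. \qed

\begin{remark}
At a hyperbolic fixed point Proposition~\ref{crossing} and Lemma~\ref{only_o} hold as well. What fails is Lemma~\ref{powers}: the Conley--Zehnder index is additive under iteration, so the constant pair of pants has index $-n$ and does not contribute to the product.
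\end{remark}

\section{Proofs of the applications}\label{proof_appls}

\subsection{Proof of Theorem~\ref{dichotomy}}

A hyperbolic fixed point is locally maximal by the Hartman--Grobman theorem. Suppose that the center space $E^c$ of the fixed point $p$ is nontrivial. By the center manifold theorem~\cite{Sh}, there is a locally invariant $C^4$ submanifold $W^c$ through $p$ tangent to $E^c$. Near $p$ the symplectic form restricts to a closed nondegenerate $2$-form of class $C^3$ on $W^c$, and Moser's argument gives Darboux coordinates of class at least $C^2$. In these coordinates the restriction of the map to $W^c$ is a $C^2$ symplectic germ whose linearization is a non-resonant rotation.

Apply Theorem~\ref{main} to arbitrarily small balls $B\subset W^c$. We obtain either a periodic orbit other than $p$, or a component $C\neq\{p\}$ of $\Inv(B)$. The set $C$ is invariant, because the map restricts to a homeomorphism of $\Inv(B)$ fixing $p$. Both assertions follow. \qed

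\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor_flows}]
The first return map to a local section transverse to $\gamma$ is a smooth symplectic germ. Its complete orbits near the fixed point correspond to the characteristics which stay near $\gamma$, and its other periodic orbits to geometrically distinct closed characteristics. An invariant continuum through the fixed point sweeps out an invariant continuum containing $\gamma$. Now apply Theorem~\ref{dichotomy}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_minimal}]
Let $O$ be the orbit of the periodic point. Theorem~\ref{dichotomy}, applied to the first return map, shows that every neighborhood of $O$ contains a compact invariant set not contained in $O$. So there are infinitely many such sets. Given a finite invariant set $F$, choose a compact neighborhood $U$ of $O$ which misses $F\setminus O$ and whose complement has nonempty interior. Then $U$ contains a complete orbit different from $O$. This orbit avoids $F$ and is not dense in its complement.
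\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_starshaped}]
There is nothing to prove if there are infinitely many prime closed characteristics. If there are finitely many then, by a theorem of Viterbo~\cite{Vi} for star-shaped hypersurfaces in $\R^{4k}$, one of them is not hyperbolic. By Corollary~\ref{cor_flows} it is properly contained in invariant continua lying in arbitrarily small neighborhoods of it, and these are infinite in number.
\end{proof}

\subsection{A resonant example}\label{example}

On $\C^2$ put $w=z_1z_2$ and $K=|z|^2\,{\rm Re}\,w$. Hamilton's equations are
\[
\dot z_1=i\,(2z_1{\rm Re}\,w+|z|^2\bar z_2),\qquad \dot z_2=i\,(2z_2{\rm Re}\,w+|z|^2\bar z_1).
\]
Hence $\dot w=i\,(4w\,{\rm Re}\,w+|z|^4)$, and
\[
\frac{d}{dt}\,{\rm Im}\,w=4({\rm Re}\,w)^2+|z|^4>0\qquad\text{for }z\neq0.
\]
Let $\psi$ be the germ of the time-one map of $K$ and, for any $\theta\in\R$, set
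\[
\varphi={\rm diag}(e^{2\pi i\theta},e^{-2\pi i\theta})\circ\psi .
\]
As $K$ is quartic, $d\varphi(0)$ is the rotation with angles $(\theta,-\theta)$. This rotation preserves $w$, so ${\rm Im}\,w$ increases strictly along every orbit of $\varphi$ other than $0$. On a compact invariant set near $0$, the maximum and the minimum of ${\rm Im}\,w$ can therefore be attained only at $0$. Such a set is reduced to the origin, and the fixed point is locally maximal.

\end{document}
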